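\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\h}{\mathfrak h}
\newcommand{\bb}{\mathfrak b}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\e}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\no}[1]{{:}#1{:}}

\begin{document}
\title[Deformed $W$-algebras at roots of unity]{Deformed $W$-algebras at roots of unity and affine $W$-algebras of arbitrary nilpotent elements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The deformed $W$-algebra $W_{q,t}(\g)$ was introduced as a deformation of the principal $W$-algebra. We prove that it degenerates to the affine $W$-algebra $W^k(\g,f)$, tensored with a $\beta\gamma$-system, for every simple Lie algebra $\g$, every nilpotent $f$ and generic $k$. In these limits $q\to1$ and $t$ tends to a root of unity. If $f$ is principal in a Levi subalgebra, the limit extends to an isomorphism with a formal completion of $W_{q,t}(\g)$. When $t^2$ tends to a root of unity of order $h+1$, one such completion is the affine Kac--Moody vertex algebra itself.
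\end{abstract}
\maketitle

\section*{Introduction}

Drinfeld--Sokolov reduction attaches a vertex algebra $W^k(\g,f)$ to each nilpotent element $f$ of a simple Lie algebra $\g$. The difference version of the reduction \cite{FRS}, \cite{SS} is built on a Coxeter element and corresponds to the principal nilpotent. Its quantum counterpart is the algebra $W_{q,t}(\g)$ of Frenkel and Reshetikhin \cite{FR}. We show that this one algebra contains the affine $W$-algebras of \emph{all} nilpotent elements. They appear on the curves
\[
t^{2d}=q^{2r^\vee(k+h^\vee)}
\]
when $q\to1$ and $t^2\to e^{2\pi\sqrt{-1}/d}$. Here $r^\vee$ is the lacing number, and $h,h^\vee$ denote the Coxeter and dual Coxeter numbers.

The classical phase space at such a point is the space of $d$-periodic difference connections in Steinberg form, which underlies the lattice $W$-algebra of \cite{SS}. We complete $W_{q,t}(\g)$ at a suitable constant connection, whose monodromy is a central element times $\exp f$. The main result, Theorem \ref{main}, identifies the completion with $W^k(\g,f)$ tensored with a $\beta\gamma$-system, to all orders in the deformation parameter. Every $f$ which is principal in a Levi subalgebra occurs. For $d=h+1$ and $f=0$ we get the affine vertex algebra $V^k(\g)$ with no additional fields, so the Kac--Moody currents are power series in the deformed $W$-currents. One more contraction gives every remaining $f$ (Theorem \ref{all}). The results are formal in $\log q$ and concern generic $k$; we do not address convergence or special levels.

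The closest earlier result is due to Hara, Jimbo, Konno, Odake and Shiraishi \cite{HJ} and to Odake \cite{O}. They relate the case $\g=\mathfrak{sl}_n$, $d=n$, to the Lepowsky--Wilson $Z$-algebra. The $r$-matrix of \cite{SS} is singular for that value of $d$, and it is excluded here. Other root of unity regimes are treated in \cite{BP}, \cite{IOY}. In type $A$ the appearance of non-principal $W$-algebras is suggested by instanton counting on orbifolds \cite{KT}, \cite{CDM}. Inverse reduction for deformed $W$-algebras of type $A$ is studied in \cite{BBF}.

Section 1 sets up $W_{q,t}(\g)$ near a root of unity and states a lifting theorem for its generators, whose proof is deferred to Section 3. Section 2 contains the main theorems and their proofs. These use one geometric fact about the Miura transform, which is established in Section 4. Section 5 lists examples.

\section{Deformed $W$-algebras near a root of unity}

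Let $G$ be the simply connected group of a simple Lie algebra $\g$ of rank $l$, with opposite Borel subgroups $HN$ and $B_-=HN_-$. We write $e_\alpha,f_\alpha$ for root vectors, $e_i,f_i,\alpha_i^\vee$ for the Chevalley generators, $\omega_i$ for the fundamental weights, $P^\vee$ for the coweight lattice and $\rho^\vee$ for the sum of the fundamental coweights. The invariant form $(\,|\,)$ gives long roots square length $2$. Put $C_{ij}=\alpha_j(\alpha_i^\vee)$ and $r_i=r^\vee(\alpha_i|\alpha_i)/2$. Choose parities $p_i\in\{0,1\}$ which differ at adjacent nodes, and let $c$ be a Coxeter element.

Fix $d\ge1$ such that \emph{$1-c^d$ is invertible on $\h$}. We call such $d$ nonresonant; every $d$ prime to $h$ qualifies. The level $k$ is generic, that is, outside a countable set. Put
\[
\xi=e^{\pi\sqrt{-1}/d},\quad \kappa=k+h^\vee,\quad \beta=r^\vee\kappa/d,\qquad q=e^\hbar,\quad t=\xi e^{\beta\hbar}.
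\]

Let $C_{ii}(q,t)=q^{r_i}t^{-1}+q^{-r_i}t$ and $C_{ij}(q,t)=(q^{C_{ij}}-q^{-C_{ij}})/(q-q^{-1})$ for $i\ne j$. Nonresonance says that all matrices $C(1,\xi^n)$ are invertible. The free fields of \cite{FR} satisfy
\begin{gather*}
[y_i(z),y_j(w)]=\sum_{n\neq0}\frac1n\,\varphi_{ij}(q^n,t^n)\Big(\frac wz\Big)^n,\\
\varphi_{ij}(q,t)=(q^{r_i}-q^{-r_i})(t-t^{-1})\,(C(q,t)^{-1})_{ij}.
\end{gather*}
One sets $Y_i=\no{e^{y_i}}$ and
\[
A_j(z)=\no{Y_j(zq^{r_j}t^{-1})\,Y_j(zq^{-r_j}t)\prod_{i\ne j}\ \prod_{m=1}^{-C_{ij}}Y_i(zq^{C_{ij}+2m-1})^{-1}}.
\]
The commutator of $\log A_i$ with $y_j$ has the same form, with $\varphi_{ij}$ replaced by $\delta_{ij}(q^{r_i}-q^{-r_i})(t-t^{-1})$.

We expand these relations in $\hbar$. For $a\in\Z/2d$ with $a\equiv p_i\pmod 2$, put $y_{i,a}(u)=y_i(\xi^ae^u)$, and let $\partial=d/du$. Summing over each residue class of $n$ modulo $d$ shows that these $ld$ fields are mutually local, with $\lambda$-bracket
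\begin{equation}\label{br}
[y_{i,a}\,{}_\lambda\, y_{j,b}]=\frac1{d\lambda}\sum_{n=0}^{d-1}\xi^{n(b-a)}\varphi_{ij}(e^{\hbar\lambda},\xi^ne^{\beta\hbar\lambda}).
\end{equation}
Let $R$ be the ring of differential polynomials in the $Y_{i,a}^{\pm1}$. Wick's rule with the contraction \eqref{br} makes $F=R[[\hbar]]$ an $\hbar$-adic vertex algebra (a vertex algebra modulo each power of $\hbar$), commutative modulo $\hbar$. Colons will denote Wick products.

The field $Y_i(e^uq^mt^a)$ is $e^{(m+\beta a)\hbar\partial}Y_{i,a}$. Arguments $z,w$ will always be of this form, with the parity of $a$ that makes the formula meaningful. By \eqref{br}, the rational contractions of \cite{FR} remain valid in $F$ under the following convention: a factor $1-q^mt^ae^{v-u}$ stands for $u-v-(m+\beta a)\hbar$ if $2d\mid a$, and is omitted otherwise.

Let $K_i\subset F$ be the closed vertex subalgebra generated by the $Y_j^{\pm1}$, $j\ne i$, and by
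\[
U_i(z)=Y_i(z)+\no{Y_i(z)A_i(zq^{-r_i}t)^{-1}}.
\]
These are the standard fields commuting with the $i$-th screening operators. We put
\[
\W=\bigcap_iK_i .
\]
This is our $\hbar$-adic form of $W_{q,t}(\g)$. Theorem \ref{main} will show that its completion is the full commutant of the screening operators, in agreement with the definition in \cite{FR}.

Let $R_i\subset R$ be the differential subalgebra generated by the reductions of the generators of $K_i$, namely by the $Y_{j,a}^{\pm1}$, $j\neq i$, and
\begin{equation}\label{U}
U_{i,a}=Y_{i,a}+Y_{i,a+2}^{-1}\prod_{j\neq i}Y_{j,a+1}^{-C_{ji}}.
\end{equation}
We grade $F$ by \emph{weight}, giving $Y,\partial,\hbar$ the weights $0,1,-1$. Each monomial in $R$ also has an $H$-weight $\nu$, to which $\partial^mY_{i,a}$ contributes $\omega_i$. Its \emph{height} is $\nu(\rho^\vee)$. The \emph{leading term} of an element of $R$ is its part of greatest height.

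\begin{theorem}\label{lift}
Reduction modulo $\hbar$ maps $\W$ onto $\bigcap_iR_i$. The algebra $\W$ is freely generated, in the topological sense, by $ld$ fields $T_{i,a}$ of weight zero whose reductions have leading terms $Y_{i,a}$.
\end{theorem}

We prove this in Section 3.

\emph{Remark.} For generic $q,t$, fields of this kind are constructed for various $\g$ in \cite{FR}, \cite{BP}, \cite{KP}, \cite{As}. We need them for all $\g$, and we need them to be regular at the root of unity. $\square$

The case $\g=\mathfrak{sl}_2$, $d=3$ shows why Kac--Moody currents may appear. There are three classical variables, and up to a factor $\{T_a,T_{a+2}\}=T_aT_{a+2}-1$. This bracket vanishes at the point $T_a=1$, and its linear part there is the Lie algebra $\mathfrak{sl}_2$. The fields $(T_a-1)/\hbar$ are therefore candidates for affine currents.

\section{Scaling limits and affine $W$-algebras}

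For a symplectic vector space $M$, let $\B(M)$ be the $\beta\gamma$-system generated by the linear functions on $M$, with $[a\,{}_\lambda\, b]=\{a,b\}$. Let $\mathcal H$ be the Heisenberg vertex algebra with $[J_i\,{}_\lambda\,J_j]=\kappa(\alpha_i|\alpha_j)\lambda$, and put $V_i=\no{\exp(-\kappa^{-1}\int J_i)}$.

\subsection{Wakimoto realizations}

Let a dominant $x_0\in\h$ define a good grading $\g=\bigoplus_{j\in\frac12\Z}\g_j$ for $f$. This means that $f\in\g_{-1}$, and that $\operatorname{ad}f:\g_j\to\g_{j-1}$ is injective for $j\ge\frac12$ and surjective for $j\le\frac12$. Put $\chi=(f|\cdot)$. Write $N=N'N_0$, where $N'=\exp\g_{>0}$ and $N_0=\exp\n_0$ with $\n_0=\n\cap\g_0$.

Let $M^0=T^*N_0\times\g_{1/2}^*$. The linear functions $\Phi_\eta$ on the second factor have brackets $\{\Phi_\eta,\Phi_{\eta'}\}=\chi([\eta,\eta'])$, and we set $\Phi_\eta=0$ for $\eta\in\g_{\ge1}$. Let $\rho_\eta$ be the symbol of the left-invariant vector field $\eta$ on $N_0$. Define a Lie algebra homomorphism $\mu^0:\n\to\C[M^0]$ by
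\begin{equation}\label{mu0}
\mu^0_\eta=\rho_\eta\quad(\eta\in\n_0),\qquad
\mu^0_\eta=\Phi_{\Ad(n_0)\eta}+\chi(\Ad(n_0)\eta)\quad(\eta\in\g_{>0}).
\end{equation}
We use the following known results.

\begin{theorem}\label{wak}
\textup{(i)} \cite[Theorem C and \S4]{G} For generic $k$, the joint kernel of the operators $\oint\mu^0_{e_i}V_i$ on $\B(M^0)\otimes\mathcal H$ is $W^k(\g,f)$.

\textup{(ii)} \cite{KW} $W^k(\g,f)$ is freely generated by fields indexed by a basis of $\g^f$. An element of degree $j$ gives a field of weight $1-j$.
\end{theorem}

For $f=0$, $x_0=0$, part (i) is the Wakimoto realization of $V^k(\g)$ \cite{F}.

Call a strictly dominant $x\in\frac1dP^\vee$ \emph{admissible} if $f_x=\sum_{\alpha(x)=1}f_\alpha$ has a good grading, given by a dominant $x_0$, such that for all roots $\alpha$
\begin{equation}\label{adm}
\alpha(x_0)<1\Rightarrow\alpha(x)<1,\qquad \alpha(x_0)>1\Rightarrow\alpha(x)>1 .
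\end{equation}
Then $m_i:=d\,\alpha_i(x)$ lies in $\{1,\dots,d\}$. Indeed, if $\alpha_i(x)>1$, then $[f_x,e_i]$ would be a nonzero element of $\bb_-$ of positive $x$-degree.

The element $x-x_0$ centralizes $f_x$, and the constructions above are equivariant for it. So we may measure all degrees by $x$. The coordinates on $M^0$ then have the weights
\begin{equation}\label{wts}
\alpha(x),\ 1-\alpha(x)\quad(\alpha>0,\ \alpha(x_0)=0);\qquad 1-\alpha(x)\quad(\alpha(x_0)=\tfrac12),
\end{equation}
all of which lie in $(0,1)$.

Let $f$ be principal in a standard Levi subalgebra with set of nodes $J$. Then $f$ is conjugate to some $f_x$ with $x$ admissible, for every large $d$. To see this, consider the affine space $\{\alpha_j=1,\ j\in J\}$. It contains the element $x_0$ defining the Dynkin grading. It also contains $\rho^\vee$, so its points in $\frac1dP^\vee$ become dense as $d$ grows. Take a regular such point $x$ close to $x_0$, and make it dominant by the Weyl group.

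\subsection{Rescaled fields and screening operators}

Fix an admissible $x$, and put $f=f_x$, $s=\exp(2\pi\sqrt{-1}\,x)\in H$ and $\hbar=\e^d$. Introduce new fields $b_{i,n}$ by
\begin{equation}\label{resc}
Y_{i,a}=\omega_i(s)\,\no{\exp\Big(\hbar\, b_{i,0}+\sum_{n=1}^{d-1}\xi^{na}\e^nb_{i,n}\Big)}.
\end{equation}
By \eqref{br}, their only nonzero brackets are
\begin{equation}\label{bb}
\begin{aligned}
{}[b_{i,d-n}\,{}_\lambda\,b_{j,n}]&=(-1)^{p_i}\varphi_{ij}(e^{\hbar\lambda},\xi^ne^{\beta\hbar\lambda})/(d\hbar\lambda),\\
[b_{i,0}\,{}_\lambda\,b_{j,0}]&=\varphi_{ij}(e^{\hbar\lambda},e^{\beta\hbar\lambda})/(d\hbar^2\lambda).
\end{aligned}
\end{equation}
These are regular and nondegenerate at $\e=0$. Thus the $b_{i,n}$ generate an $\e$-adic vertex algebra $\F\supset F$ with $\F/\e\F=\B(M)\otimes\mathcal H$, where $\dim M=l(d-1)$. We extend the grading by giving $\e$, $b_{i,n}$ $(n>0)$ and $b_{i,0}$ the weights $-1/d$, $n/d$ and $1$. The \emph{completion of $\W$ at $x$} is
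\[
\widehat\W_x=\text{the $\e$-adic closure of }\ \W[\e^{\pm1}]\cap\F .
\]

Write $\log A_i(\xi^ae^u)=\log\alpha_i(s)+\hbar a_{i,0}+\sum_n\xi^{na}\e^na_{i,n}$, and put
\begin{gather*}
\psi_{i,n}=(\xi^ne^{\beta\hbar\partial}-\xi^{-n}e^{-\beta\hbar\partial})^{-1}a_{i,n}\quad(0<n<d),\qquad
\partial\psi_{i,0}=\frac{\hbar\partial}{2\sinh\beta\hbar\partial}\,a_{i,0},\\
S_{i,a}=\xi^{m_ia}\,\no{\exp\Big(\psi_{i,0}+\sum_{n=1}^{d-1}\xi^{na}\e^n\psi_{i,n}\Big)}\qquad(a\equiv p_i).
\end{gather*}
With shifted arguments understood as before, $S_i(zt)=\no{A_i(z)S_i(zt^{-1})}$. This is the screening current $S_i^-$ of \cite{FR}. The screening operator is
\[
Q_i=\frac{(-1)^{p_i}}d\,\e^{m_i-d}\sum_a\oint S_{i,a}(u)\,du .
\]

The operator $Q_i$ annihilates $K_i$. Indeed, $S_i$ has no contraction with $Y_j$ for $j\neq i$, and the contraction of $Y_i(z)$ with $S_i(w)$ is $(1-q^{-r_i}w/z)/(1-q^{r_i}w/z)$. So the two terms of $U_i(z)S_i(w)$ have simple poles at $w=zq^{-r_i}$ and at $w=zq^{-r_i}t^2$. By the difference equation their residues are $\mp2r_i\hbar\,\no{Y_i(z)S_i(zq^{-r_i})}$, and these cancel.

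\begin{theorem}\label{main}
Let $d$ be nonresonant, $x$ admissible and $k$ generic. Then $\widehat\W_x$ is the joint kernel of the $Q_i$ in $\F$, and there is an isomorphism of graded vertex algebras
\[
\widehat\W_x\simeq\big(W^k(\g,f_x)\otimes\B(M')\big)[[\e]],\qquad \dim M'=ld-\dim\g^{f_x}.
\]
In particular, $\widehat\W_x\simeq V^k(\g)[[\e]]$ for $d=h+1$ and $x=\rho^\vee/d$.
\end{theorem}

\begin{theorem}\label{all}
Let $d=h+1$, let $k$ be generic, and let $f\in\g$ be any nilpotent element. Put $\hbar=\delta^{3d}$. There is a homomorphism of vertex algebras
\[
\W\to\big(W^k(\g,f)\otimes\B(M')\big)[[\delta]],\qquad\dim M'=\dim\g-\dim\g^f,
\]
whose image becomes dense when $\delta^{\pm1}$ are adjoined. Hence every field of $W^k(\g,f)\otimes\B(M')$ is the limit as $\delta\to0$ of a normally ordered differential polynomial in the $T_{i,a}$ with coefficients in $\C[\delta^{\pm1}]$.
\end{theorem}

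\subsection{The limit of the screening operators}

The bracket of the fields $\psi$ is obtained by replacing $\varphi_{ij}$ with $-(q^{r_i}-q^{-r_i})C_{ij}(q,t)/(t-t^{-1})$. At $\e=0$ the contraction of $\psi_{i,0}$ with $\psi_{j,0}$ is therefore $\kappa^{-1}(\alpha_i|\alpha_j)\log(u-v)$, so $\no{e^{\psi_{i,0}}}$ becomes $V_i$. The $\psi_{i,n}$ with $0<n<d$ become coordinates on $M$, with
\begin{equation}\label{pb}
\{\psi_{i,d-n},\psi_{j,n}\}=-(-1)^{p_i}\,\frac{2r_i}d\,\frac{C_{ij}(1,\xi^n)}{\xi^n-\xi^{-n}}.
\end{equation}
Let $E_i$ be the coefficient of $w^d$ in
\[
X_i(w)=w^{m_i}\exp\sum_{n=1}^{d-1}\psi_{i,n}w^n .
\]
The sum over $a$ in $Q_i$ retains only the powers of $w$ divisible by $d$. Hence $Q_i$ is regular in $\e$, and
\begin{equation}\label{Q0}
Q_i\equiv\oint E_iV_i\pmod\e .
\end{equation}

\begin{lemma}\label{moment}
There is a Lie algebra homomorphism $\mu:\n\to\C[M]$ such that $\mu_{e_i}$ is a nonzero multiple of $E_i$ and $\mu_{e_\alpha}$ has weight $1-\alpha(x)$. The $\mu_{e_\alpha}$ with $\alpha(x)<1$ have independent differentials at $0$. Those with $\alpha(x)=1$ are nonzero constants.
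\end{lemma}

\begin{proof}
Put $X_{i,a}=X_i(\xi^aw)$ and
\[
\Lambda_a=\prod_{p_i\equiv a}\exp(X_{i,a}f_i),\qquad P(w)=\Lambda_{2d-1}\cdots\Lambda_0 .
\]
Then $P(\xi^2w)$ is the conjugate of $P(w)$ by $\Lambda_1\Lambda_0=1+O(w)$. So the first nonzero term of $P-1$ has degree divisible by $d$, and
\[
P=1+w^dZ+O(w^{d+1}),\qquad Z:M\to\n_- .
\]
Set $\mu_\eta=(Z|\eta)/2r^\vee$. The weights are as stated, and $\mu_{e_i}=(-1)^{p_i}\frac d{2r_i}E_i$.

Fix $i$ and put $D=-\{\mu_{e_i},\cdot\}$. Let $\sigma(w)=O(w)$ solve $\sigma(\xi w)-\sigma(\xi^{-1}w)\equiv X_i(w)$ modulo $w^d$. By \eqref{pb}, modulo $w^{d+1}$,
\[
DX_i=(\sigma(\xi w)+\sigma(\xi^{-1}w))X_i,\qquad DX_j=C_{ij}\,\sigma(w)X_j\quad(j\ne i).
\]
Define $\sigma_a$, $a\in\Z$, by $\sigma_{p_i}=\sigma(\xi^{p_i-1}w)$, by $\sigma_{a+1}=\sigma_a+X_{i,a}$ for $a\equiv p_i$, and by $\sigma_{a+1}=\sigma_a$ otherwise. Put $\gamma_a=e_i-\sigma_a\alpha_i^\vee$. A $2\times2$ matrix computation turns the formulas for $DX_i$ and $DX_j$ into
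\[
D\Lambda_a\equiv\gamma_{a+1}\Lambda_a-\Lambda_a\gamma_a .
\]
Hence $DP\equiv\gamma_{2d}P-P\gamma_0$. Here $\gamma_0=e_i+O(w)$, and $\gamma_{2d}-\gamma_0$ is $\h$-valued of order $w^d$. So $DZ\equiv[e_i,Z]$ modulo $\h$, which says that $\{\mu_{e_i},\mu_\eta\}=\mu_{[e_i,\eta]}$. Since the $e_i$ generate $\n$, the map $\mu$ is a homomorphism.

For the last two assertions, insert a constant term $\psi_{i,0}$ in the exponent of $X_i$, and differentiate at $\psi=0$. Let $0\ne\eta\in\n$ have $x$-degree $n/d\le1$, and let $N_-$ act on $\n=\n_-^*$ by the coadjoint action. The equation $\eta_0(\xi^2w)=\Lambda_1\Lambda_0\,\eta_0(w)$ has a solution
\[
\eta_0(w)=\eta+\sum_{0<m<n}w^m\eta^{(m)},\qquad \eta^{(m)}\text{ of degree }(n-m)/d,
\]
because $\xi^{2m}\ne1$ for these $m$. Put $\eta_{a+1}=\Lambda_a\eta_a$. Then
\[
\Big(\frac{\partial P}{\partial\psi_{i,d-n}}P^{-1}\Big|\,\eta_{2d}\Big)=\sum_{a\equiv p_i}(\xi^aw)^{d-n}X_{i,a}\,(f_i|\eta_a).
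\]
Each summand is the same constant times $(\xi^aw)^d$, so the $d$ summands are equal. The coefficient of $w^d$ on the left is $2r^\vee\partial\mu_\eta/\partial\psi_{i,d-n}$.

Suppose that these derivatives vanish for all $i$. Then $(f_i|\eta_a)=0$ whenever $a\equiv p_i$, so $\eta_0$ annihilates all vectors $\Ad(\Lambda_{a-1}\cdots\Lambda_0)^{-1}f_i$. For $w\neq0$ these span $\n_-$. Indeed, $h$ consecutive parity classes form a reduced word for the longest element $w_0$ \cite[Ch.~V, \S6, Ex.~2]{B}, and the corresponding product map $(\C^\times)^{\dim N}\to N_-$ is an open embedding \cite{FZ}. Thus $\eta=0$, a contradiction.

For $n<d$ this proves the independence. For $n=d$ and $\eta=e_\alpha$, the derivatives in $\psi_{i,0}$ are multiples of $\mu_\eta$ itself, so $\mu_\eta\ne0$.
\end{proof}

The roots with $\alpha(x)=1$ are positive and their differences are not roots, so they are linearly independent. After rescaling the $e_i$ we may therefore assume that $\mu_{e_\alpha}=\chi(e_\alpha)$ for these roots.

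\begin{lemma}\label{normal}
There is a graded symplectic vector space $M'$ and a graded isomorphism $\B(M)\simeq\B(M^0)\otimes\B(M')$ which takes $\mu_\eta$ to $\mu^0_\eta$.
\end{lemma}

\begin{proof}
Let $\bar N$ be the quotient of $N$ by the root subgroups with $\alpha(x)\geq1$. Both $\mu$ and $\mu^0$ generate algebraic actions of $\bar N$, since their Hamiltonian vector fields lower weights. The action on $M$ is infinitesimally free at $0$ by Lemma \ref{moment}. The same holds on $M^0$ by \eqref{mu0}, \eqref{adm} and the injectivity of $\operatorname{ad}f$ on $\g_1$.

In both cases the symplectic form restricts to $\chi([\cdot,\cdot])$ on the tangent space of the orbit. In $M^0$ this tangent space is coisotropic, since it contains the directions of $N_0$ and $\g_{1/2}^*$. By the graded form of Witt's theorem we may identify $M$ linearly with some $M^0\times M'$, so that $\mu$ and $\mu^0$ agree to first order at $0$.

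All weights are positive, so a graded polynomial map with invertible linear part is an isomorphism. If $\Sigma$ is a graded complement to the tangent space of the orbit, it follows that $M\simeq\bar N\times\Sigma$. It also follows that the $\mu^0_{e_\alpha}$ with $\alpha(x)<1$ belong to a homogeneous coordinate system. Hence there is a graded map $\Sigma\to M^0\times M'$, tangent to the inclusion, which pulls $\mu^0$ back to $\mu$. Its $\bar N$-equivariant extension is an isomorphism with the same property.

We now have two symplectic forms $\omega,\omega'$ of weight $1$ on $M$. They agree at $0$ and have the same moment map for the same action. Let $\vartheta$ be the contraction of $\omega'-\omega$ with the Euler field. Then $d\vartheta=\omega'-\omega$, and $\vartheta$ vanishes on the orbits. So Moser's vector fields for the segment from $\omega$ to $\omega'$ preserve $\mu$. They have weight $0$ and vanish to second order at $0$, so their flow is polynomial and graded. This gives a graded symplectomorphism $M\simeq M^0\times M'$ matching $\mu$ with $\mu^0$.

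Finally, a polynomial of weight less than $1$ has no ordering ambiguity in $\B(M)$. The $\lambda$-bracket of two such polynomials is their Poisson bracket, since a double contraction would have negative weight. The symplectomorphism therefore lifts to the $\beta\gamma$-systems.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We give the last step in a form which will be used twice. Let $\F$ be a deformation of $\B(M)\otimes\mathcal H$ over $\C[[\e]]$ defined by Wick's rule. Assume that it is graded, with generators of nonnegative weight and $\e$ of negative weight. Let $K$ be the joint kernel of a family of homogeneous screening operators on $\F$, and $K^0$ the joint kernel of their reductions modulo $\e$.

The \emph{symbol} of a homogeneous element of $\F[\e^{-1}]$ is the formal series obtained by deleting all Wick monomials which contain a derivative and putting $\e=1$. It is multiplicative for the normally ordered product. The \emph{initial form} of a series is its part of lowest weight.

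\begin{proposition}\label{rigid}
Suppose that $K^0$ has a conformal vector $L$ which induces its grading, and that $K^0$ is freely generated by fields of weights $0<\Delta_1\le\dots\le\Delta_n$. Let $\mathcal V\subset K[\e^{-1}]$ be a vertex subalgebra over $\C[\e^{\pm1}]$. Suppose that $\mathcal V$ contains homogeneous elements $v_1,\dots,v_n$ whose symbols have algebraically independent initial forms of weights $\Delta_1,\dots,\Delta_n$.

Then each homogeneous element of $K$ is a limit of elements of $\mathcal V\cap K$ of the same weight, and $K\simeq K^0[[\e]]$ as a graded vertex algebra.
\end{proposition}

\begin{proof}
Multiply $v_a$ by a power of $\e$ so that it has weight $\Delta_a$. We remove its pole in $\e$ by induction on $\Delta_a$. Assume that $v_b\in K$ whenever $\Delta_b<\Delta_a$, and consider the ordered differential monomials in the reductions of these $v_b$. The part of such a monomial with the fewest derivatives is the same monomial in the initial forms. These parts are linearly independent by the Jacobian criterion. Counting dimensions, the monomials form a basis of $K^0$ in all weights below $\Delta_a$.

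If $v_a$ has a pole, its most singular coefficient lies in $K^0$, has weight below $\Delta_a$, and has zero symbol. So it is a combination of basis monomials each of which contains a derivative. Subtract the same combination of the $v_b$, times the appropriate power of $\e$. This lowers the order of the pole and does not change the symbol. After finitely many steps $v_a\in K$.

The same count now shows that the reductions of all the $v_a$ generate $K^0$. Since $K\cap\e\F=\e K$, we get $K/\e K=K^0$ and the first assertion.

Next we construct a lift $\tilde L\in K$ of $L$, of weight $2$, with $\tilde L_{(0)}=\partial$ on $K$. Suppose that $\partial-\tilde L_{(0)}\equiv\e^mD$ modulo $\e^{m+1}$, with $m>0$. Then $D$ is a derivation of $K^0$ which commutes with $\partial$ and raises weights by some $\Delta>1$. For $v=DL$ we get
\[
v_{(0)}=[D,L_{(0)}]=0,\qquad v_{(1)}=[D,L_{(1)}]=-\Delta D .
\]
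By skew symmetry, $0=v_{(0)}L\in\partial\big((\Delta+1)v+\partial K^0\big)$. Since $\partial$ is injective in positive weights, $v=\partial v'$ for some $v'$, and then $D=\Delta^{-1}v'_{(0)}$. Adding to $\tilde L$ a homogeneous lift of $\Delta^{-1}v'$, multiplied by $\e^m$, improves the approximation. In the limit we obtain the required $\tilde L$.

The operator $\tilde L_{(1)}$ is triangular on the part of $K$ of weight $\Delta$. Its eigenvalue is $\Delta$ on the coefficient of $\e^0$ and is larger on the coefficients of higher powers of $\e$. So each $a\in K^0$ of weight $\Delta$ has a unique homogeneous lift $\tilde a$ with $\tilde L_{(1)}\tilde a=\Delta\tilde a$. Because $\tilde L_{(0)}=\partial$, the commutator formula gives
\[
[\tilde L_{(1)},\tilde a_{(m)}]=(\Delta-m-1)\tilde a_{(m)} .
\]
By uniqueness, $a\mapsto\tilde a$ respects all products. It extends to the required isomorphism.
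\end{proof}

We return to Theorem \ref{main}. By \eqref{Q0}, Lemma \ref{normal} and Theorem \ref{wak},
\[
K^0=W^k(\g,f)\otimes\B(M').
\]
This algebra is freely generated by fields of positive weight. Their number is $ld$, because $\dim\g^f=\dim\g_0+\dim\g_{1/2}=l+\dim M^0$.

Take the usual conformal vector of $\B(M)\otimes\mathcal H$ for our grading, with its linear term chosen so that $V_i$ has weight $\alpha_i(x)$. Each $E_iV_i$ is then primary of weight $1$, so this vector lies in $K^0$.

Proposition \ref{geom} below provides Laurent polynomials in $\bigcap_iR_i$ whose expansions \eqref{resc} have algebraically independent initial forms of the required weights. By Theorem \ref{lift} they are the symbols of elements of $\W$ of weight zero. Proposition \ref{rigid}, applied to $\mathcal V=\W[\e^{\pm1}]$, proves the theorem. For $d=h+1$ and $x=\rho^\vee/d$ we have $f_x=0$, $x_0=0$ and $ld=\dim\g$. \qed

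\subsection{Arbitrary nilpotent elements}

To prove Theorem \ref{all} we contract $V^k(\g)$ at the point $f$. This is a vertex algebra analogue of Losev's decomposition theorem \cite{L}; compare also \cite{AKM}.

Conjugate $f$ so that its Dynkin grading is given by a dominant $x_0$. Write the Wakimoto realization of $V^k(\g)$ on $\B(T^*N')\otimes\B(T^*N_0)\otimes\mathcal H$. Its screening currents are $\rho_{e_i}V_i$ for $e_i\in\n_0$, and $\rho'_{\Ad(n_0)e_i}V_i$ otherwise, where $\rho'$ denotes symbols of left-invariant vector fields on $N'$. Let $a^*_\alpha$ be exponential coordinates on $N'$, with momenta $a_\alpha$. Apply the automorphism
\[
a_\alpha\mapsto\delta^{-2}\chi(e_\alpha)+\delta^{-1}a_\alpha,\qquad a^*_\alpha\mapsto\delta a^*_\alpha .
\]
Give $\delta$ weight $-\frac12$ and the new $a_\alpha,a_\alpha^*$ weight $\frac12$. The coordinates and momenta on $N_0$ keep the weights $0$ and $1$, and the currents of $V^k(\g)$ remain homogeneous.

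As $\delta\to0$, we have $\delta^2\rho'_\eta\to\chi(\eta)$ for $\eta\in\g_1$. For $\eta\in\g_{1/2}$, the field $\delta\rho'_\eta$ tends to a linear field $\Phi_\eta$, and $\{\Phi_\eta,\Phi_{\eta'}\}=\chi([\eta,\eta'])$. So the normalized screening operators tend to those of Theorem \ref{wak}. Let $K$ be their joint kernel over $\C[[\delta]]$. Then $K^0=W^k(\g,f)\otimes\B(M')$, where $M'$ has weight $\frac12$ and dimension $2\dim\g_{>0}-\dim\g_{1/2}=\dim[f,\g]$.

We check the last hypothesis of Proposition \ref{rigid} for $\mathcal V=V^k(\g)[\delta^{\pm1}]$. Up to an overall sign, the symbols of the currents are the components of the Springer map
\[
y=\Ad(n')(f+y_0+y_-),\qquad n'\in N',\quad y_0\in\g_0,\quad y_-\in\g_{<0}.
\]
Here $y_0$ is the dominant Springer map $T^*N_0\times\h\to\g_0$, of weight $1$, and $(f+y_-|\eta)=\rho'_\eta$. The initial forms of $\log n'$ and $y_-$ are linear coordinates of weight $\frac12$ on $T^*N'$.

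Let $\mathcal S$ be $f$ plus a graded complement of $[f,\g]$, and let $\mathfrak u$ be a graded complement of $\g^f$ in $\g_{\le0}$. The map $(n',v,y)\mapsto\Ad(n'e^v)y$ identifies formal neighbourhoods in $N'\times\mathfrak u\times\mathcal S$ and in $\g$. It gives an $N'$-invariant projection $\pi$ onto $\mathcal S$. This projection is homogeneous for the Kazhdan grading, in which a coordinate on $\g_j$ has weight $1+j$.

Our weights equal the Kazhdan weights on $\g_0+\g_{-1/2}$ and exceed them on $\g_{\le-1}$. So the initial forms of the coordinates of $\pi(y)$ are their restrictions to $f+\g_{-1/2}+\g_0$, provided these are nonzero. The restrictions are in fact algebraically independent. Indeed, $\operatorname{ad}y_0$ is invertible on $\g_{>0}$ for generic $y_0$, so $N'\cdot(f+\g_{-1/2}+\g_0)$ is dense in $f+\g_{\ge-1/2}$, which contains $\mathcal S$.

Next, the part of $y$ of weight $\frac12$ is $[\log n',f]+y_-$. This linear map has image $[f,\g]$, and the $\g_{-1/2}$-component of $y_-$ identifies its kernel with $\g_{-1/2}$. It therefore supplies $\dim[f,\g]$ further initial forms of weight $\frac12$, independent of the previous ones. Truncate the coordinates of $\pi$ to polynomials. Proposition \ref{rigid} now shows that $K\simeq K^0[[\delta]]$ and that $V^k(\g)[\delta^{\pm1}]\cap K$ is dense in $K$.

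It remains to compose the two limits. By Theorem \ref{main}, $T_{i,a}=\sum_m\e^mv_m$, where $v_m\in V^k(\g)$ has weight $m/d$ in the grading by $\rho^\vee/d$. Each current has weight at least $1/d$ in this grading, so $v_m$ has PBW degree at most $m$. The series with this property form a closed vertex subalgebra of $V^k(\g)[[\e]]$, which contains $\W$ by Theorem \ref{lift}. The currents lie in $\delta^{-2}K$, so the substitution $\e=\delta^3$ maps this subalgebra homomorphically to $K$.

Finally, by Proposition \ref{rigid} each current is a limit of elements of $\W[\e^{\pm1}]$ of the same weight. The same estimate shows that their images converge $\delta$-adically. This proves the density, and with it Theorem \ref{all}. \qed

\section{The Lifting Theorem}

We prove Theorem \ref{lift} by reduction to rank two. The method comes from the theory of $q$-characters \cite{FM}, \cite{H}.

Let $D_i\subset R$ be the span of the monomials which contain no negative power of any $Y_{i,a}$. Substituting $U_{i,a}$ for $Y_{i,a}$ in such a monomial, of $H$-weight $\nu$, gives an element of $R_i$ with that leading term. Its $H$-weights lie on the segment from $s_i\nu$ to $\nu$, where $s_i$ is the simple reflection. These elements form a basis of $R_i$.

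\begin{lemma}\label{one}
$K_i\cap\hbar F=\hbar K_i$ and $K_i/\hbar K_i=R_i$.
\end{lemma}

\begin{proof}
Let $a(z)*b(w)$ denote the product of two fields divided by the contraction of their leading monomials. That contraction is a scalar series in $\hbar/(u-v)$ with constant term $1$. For two generators of $K_i$ the result is their Wick product, unless both are $U_i$. In that case write $U_i=U^++U^-$ for the two terms. Then
\begin{multline}\label{UU}
U_i(z)*U_i(w)=\no{U^+(z)U^+(w)}+\Omega(w/z)\no{U^-(z)U^+(w)}\\
+\Omega(z/w)\no{U^+(z)U^-(w)}+\no{U^-(z)U^-(w)},
\end{multline}
where
\[
\Omega(y)=\frac{(1-q^{2r_i}y)(1-t^{-2}y)}{(1-y)(1-q^{2r_i}t^{-2}y)} .
\]
The poles at $w=z$ cancel. At the poles $w=z(q^{-2r_i}t^2)^{\pm1}$ the fields $Y_i$ cancel, and the residue is $\hbar$ times a Wick monomial in the $Y_j$, $j\ne i$.

Thus, for any two generators, $a(z)b(w)$ is a scalar series times the sum of a regular series and such polar terms. Comparing nonnegative powers of $u-v$ expresses the coefficients of the regular series, in a triangular way, through the products $a_{(-m-1)}b$. In particular, Wick monomials in the $Y_j$ are series of normally ordered monomials in the $Y_j$. Comparing negative powers shows that each $a_{(m)}b$, $m\ge0$, is $\hbar$ times a series of normally ordered differential monomials in the generators.

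By the noncommutative Wick formulas and induction on the power of $\hbar$, the ordered monomials span $K_i$ topologically. Their reductions form a basis of $R_i$, which gives both assertions.
\end{proof}

\begin{lemma}\label{two}
For $i\ne j$, reduction maps $K_i\cap K_j$ onto $R_i\cap R_j$. Every monomial in $D_i\cap D_j$ is the leading term of an element of $R_i\cap R_j$.
\end{lemma}

\begin{proof}
Call the two nodes $1,2$, with $r_1\le r_2$. We shall find fields in $K_1\cap K_2$ whose reductions have leading terms $Y_{1,a}$ and $Y_{2,a}$, the other $H$-weights being lower by sums of $\alpha_1$ and $\alpha_2$. This suffices. Together with the remaining $Y_m^{\pm1}$, such fields produce every leading monomial in $D_1\cap D_2$. Successive subtraction of leading terms stops, because only finitely many weights in $\nu-\Z_{\ge0}\alpha_1-\Z_{\ge0}\alpha_2$ are dominant at both nodes.

If the nodes are not adjacent, take $U_1$ and $U_2$. Otherwise abbreviate $A_j(zq^{-m}t^a)$ to $j^a_m$, and consider the sequences
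\[
A_2:\ 1^1_{r_1},\,2^2_{2r_1};\qquad C_2:\ 1^1_1,\,2^2_3,\,1^3_5;\qquad G_2:\ 1^1_1,\,2^2_4,\,1^3_7,\,1^3_5,\,2^4_8,\,1^5_{11}.
\]
Let $\Gamma_0=Y_1(z)$, and let $\Gamma_n$ be the Wick quotient of $\Gamma_{n-1}$ by the $n$-th entry. Put $T(z)=\sum_n\Gamma_n$, except that in type $G_2$ the term $\Gamma_3$ has the coefficient $\Omega(q^2)$ of the node $1$. These are the fields of \cite{FR}, \cite{BP}.

Fix $j\in\{1,2\}$ and group together the consecutive terms joined by entries $j$. By the formula for $A_j$, each group is either a monomial free of $Y_j$ or the Wick product of such a monomial with one $U_j$. The only exception is the group of $\Gamma_2,\Gamma_3,\Gamma_4$ in type $G_2$. It is the Wick product of a monomial free of $Y_1$ with $U_1(zq^{-4}t^2)*U_1(zq^{-6}t^2)$, by \eqref{UU} and $\Omega(q^{-2})=0$. By the proof of Lemma \ref{one}, all groups lie in $K_j$. So $T\in K_1\cap K_2$.

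The product $T(z)*T(w)$ is a sum of Wick monomials with coefficients rational in $(u-v)/\hbar$. Its expansion in $u-v$ has coefficients in $K_1\cap K_2$. By Lemma \ref{one} and the linear independence of partial fractions, so does each of its polar parts. Take the residue at $w=zq^{-2r_1}t^2$ and divide it by $\hbar$. By \eqref{UU}, its leading term is a nonzero multiple of $Y_2$ times a monomial in the remaining $Y_m$. Dividing by that monomial gives the second field.
\end{proof}

\begin{lemma}\label{glue}
Let $v_1,\dots,v_l\in R$ satisfy $v_i-v_j\in R_i+R_j$ for all $i,j$. Then there is $v\in R$ with $v-v_i\in R_i$ for all $i$. Its height is at most the greatest height of the $v_i$.
\end{lemma}

\begin{proof}
The leading term of an element $r+r'$ of $R_i+R_j$ lies in $D_i+D_j$. Indeed, if the leading terms of $r$ and $r'$ cancel, they lie in $D_i\cap D_j$. By Lemma \ref{two} we may then lower the heights of $r$ and $r'$ without changing their sum.

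Consider the parts $\bar v_i$ of the $v_i$ in the greatest height that occurs. We have $\bar v_i-\bar v_j\in D_i+D_j$. So a monomial lying in neither $D_i$ nor $D_j$ has the same coefficient in $\bar v_i$ and $\bar v_j$. Hence some combination $\bar v$ of the monomials which occur satisfies $\bar v_i-\bar v\in D_i$ for all $i$. Subtracting $\bar v$ and a suitable element of $R_i$ from each $v_i$ lowers the greatest height and preserves the hypothesis. Under this operation all $H$-weights stay in a fixed Weyl-invariant convex polytope, so the process stops.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lift}]
Suppose that $v\in F$ satisfies $v\in K_i+\hbar^nv_i$ for all $i$, with $n\ge1$ and $v_i\in F$. For $n=1$ this holds for every lift of an element of $\bigcap R_i$. Applying Lemmas \ref{one} and \ref{two} $n$ times, we get $v\in(K_i\cap K_j)+\hbar^nF$. Hence $v_i-v_j\in R_i+R_j$ modulo $\hbar$. By Lemma \ref{glue} we can change $v$ by a multiple of $\hbar^n$ so as to replace $n$ by $n+1$. This proves surjectivity.

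Now apply Lemma \ref{glue} to $v_i=U_{i,a}-Y_{i,a}$ and $v_j=0$ for $j\ne i$. We obtain an element $Y_{i,a}+v$ of $\bigcap R_j$ with leading term $Y_{i,a}$. Let $T_{i,a}$ be the component of weight zero of a lift of it. The differential monomials in the reductions of the $T_{i,a}$ have as leading terms exactly the monomials of $\bigcap D_j$. These have nonnegative height, so we get a basis of $\bigcap R_j$. Since $\W\cap\hbar F=\hbar\W$, the theorem follows.
\end{proof}

\section{The Miura Transform near a Constant Connection}

This section supplies the functions used in the proof of Theorem \ref{main}.

\begin{proposition}\label{geom}
The algebra $\bigcap_iR_i$ contains $ld$ Laurent polynomials in the $Y_{i,a}$ whose expansions \eqref{resc} have algebraically independent initial forms. The weights of these forms are those of the free generators of $W^k(\g,f)\otimes\B(M')$.
\end{proposition}

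Let $\phi_i:SL_2\to G$ be the root homomorphisms, and put
\[
\mathsf x_i(b)=\phi_i\begin{pmatrix}1&b\\0&1\end{pmatrix},\quad
\mathsf g_i(\theta)=\phi_i\begin{pmatrix}\theta&-1\\1&0\end{pmatrix},\quad
\mathsf l_i(y)=\phi_i\begin{pmatrix}y&0\\1&y^{-1}\end{pmatrix}.
\]
Set $g_a=\prod_{p_i\equiv a}\mathsf g_i(\theta_{i,a})$ and $L_a=\prod_{p_i\equiv a}\mathsf l_i(Y_{i,a})$. Let $\bar s_a$ be the value of $g_a$ at $\theta=0$. Every element of $N\bar s_aN$ is uniquely of the form $g_an$ with $n\in N$, and the elements $L_a$ form $B_-\cap N\bar s_aN$. Products of $h$ consecutive factors $g_a$ parametrize $N\bar w_0$ isomorphically.

Let $L'_a\in N\bar s_aN$ be any sequence. The equations
\begin{equation}\label{gauge}
n_{a+1}L'_a=g_an_a,\qquad n_a\in N,
\end{equation}
determine $g_a$ and $n_a$ from $n_{a+1}$. After $h$ steps the result no longer depends on the initial value, since $n_a$ must be the right factor in the decomposition of $L'_{a+h-1}\cdots L'_a\in N\bar w_0N$. So \eqref{gauge} has a unique solution. It is polynomial in the $L'_a$, and periodic if they are. This is the lattice cross-section theorem of \cite{SS}. For $L'_a=L_a$ it defines the Miura transform $Y\mapsto\theta$ from the torus $\mathbf H=(\C^\times)^{ld}$ to $\mathbf S=\C^{ld}$.

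\begin{lemma}\label{inR}
The functions $\theta_{i,a}(Y)$ belong to $\bigcap_jR_j$.
\end{lemma}

\begin{proof}
We have $\mathsf x_j(b)\mathsf l_j(y)=\mathsf g_j(y+b)\mathsf x_j(y^{-1})$, and $\mathsf x_j(b)\mathsf l_i(y)=\mathsf l_i(y)\mathsf x_j(by^{-C_{ij}})$ for $i\ne j$. By \eqref{U}, a gauge transformation with values in $\mathsf x_j(\C)$ replaces each $\mathsf l_j(Y_{j,a})$ by $\mathsf g_j(U_{j,a})$ and leaves the other factors unchanged. The new sequence is defined over $R_j$, and it has the same $\theta$.
\end{proof}

\emph{Remark.} The relation of these functions to $q$-characters is the subject of \cite{FL}, \cite{Z}. $\square$

Let $\mathsf M(\theta)=g_{2d-1}\cdots g_0$ be the monodromy. The map $Y\mapsto(\theta,n_0B_-)$ identifies $\mathbf H$ with an open subscheme of the scheme of pairs consisting of $\theta$ and a flag fixed by $\mathsf M(\theta)$. Indeed, if all transports of such a flag by the $g_a$ have the form $n_aB_-$, then $n_{a+1}^{-1}g_an_a$ lies in $B_-\cap N\bar s_aN$ and recovers $Y$.

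\begin{lemma}\label{trans}
The map $\mathsf M:\mathbf S\to G$ is transversal to all conjugacy classes.
\end{lemma}

\begin{proof}
Let $\eta_0\in\g$ be fixed by $\Ad\mathsf M$ and orthogonal to the image of $d\mathsf M$. The sequence $\eta_{a+1}=\Ad(g_a)\eta_a$ is periodic, and $\eta_{a+1}$ is orthogonal to $dg_a\,g_a^{-1}$. Since $h$ consecutive factors sweep out $N\bar w_0$, each $\eta_a$ is orthogonal to $\n$, so it lies in $\h+\n$. An element of $N\bar w_0$ takes $\eta_a$ to $\eta_{a+h}$, so in fact $\eta_a\in\h$. Then $\eta_{a+1}=\bar s_a\eta_a$. Hence $\eta_0$ is fixed by the $d$-th power of a Coxeter element, and $\eta_0=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{geom}]
We work in the formal neighbourhoods of the point $Y_{i,a}=\omega_i(s)$ of $\mathbf H$ and of its image in $\mathbf S$. Both points are fixed by the rotation $\tau:a\mapsto a+2$.

At the base point $L_1L_0\in sN_-$. It is conjugate under $N_-$ to $su$, where $u\in N_-$ commutes with $s$. Elements of the Steinberg section are regular \cite{St}, so $u$ is regular in the centralizer of $s$. The roots with $\alpha(x)=1$ are simple roots of this centralizer, so all the corresponding components of $\log u$ are nonzero. By \eqref{adm} and goodness, $[f,\g]$ contains all root spaces of $x$-degree at most $-1$. Conjugating by the centralizer of $s$ in $B_-$, we may therefore assume that $d\cdot\log u=f$.

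The element $s^d$ is central, so we can write $\mathsf M=s^d\exp\mathsf m$, with $\mathsf m$ nilpotent at the base point. Rotation conjugates $\mathsf m$ by $g_1g_0$, or equally by $g'=g_1g_0\exp(-\mathsf m/d)$. The product of the $d$ rotations of $g'$ is $s^d$. So $g'$ is a cocycle of $\Z/d$ with values in the adjoint group. A finite group has trivial cohomology in a pro-unipotent group. After a change of frame, therefore, $g'=s$ and
\[
\mathsf m(\tau\theta)=\Ad(s)\,\mathsf m(\theta).
\]
In this frame the base point has $\mathsf m=f$, and its flag is $B_-$.

Let $\mathcal S$ be $f$ plus a complement of $[f,\g]$, and let $\mathfrak u$ be a complement of $\g^f$, both graded by $x$ and $x_0$. Write uniquely $\mathsf m=\Ad(e^v)\pi$ with $v\in\mathfrak u$ and $\pi\in\mathcal S$. The map $\pi$ is equivariant, and it is a submersion by Lemma \ref{trans}. Complete its components by eigenfunctions of $\tau$ to a coordinate system. We get equivariant isomorphisms of formal neighbourhoods
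\[
\mathbf S\simeq\mathcal S\times V,\qquad \mathbf H\simeq\widetilde{\mathcal S}\times V,
\]
where $\widetilde{\mathcal S}=\{(y,gB_-):y\in\mathcal S\cap\Ad(g)\bb_-\}$ is taken at the point $(f,B_-)$.

The Kazhdan action $(y,gB_-)\mapsto(\lambda\Ad(\lambda^x)y,\lambda^xgB_-)$ fixes this point, and $\tau$ multiplies a function of Kazhdan weight $\Delta$ by $e^{2\pi\sqrt{-1}\Delta}$. Let $\operatorname{ch}$ denote the sum of $\lambda^\Delta$ over a system of homogeneous coordinates. Since the grading is good, the tangent space of $\mathcal S$ is $\g_{\ge-1/2}/[f,\g_{\ge1/2}]$. Moreover, $\widetilde{\mathcal S}$ is the transversal preimage of $\mathcal S$ in $N\times\bb_-$. Thus
\begin{align*}
\operatorname{ch}\mathcal S&=l\lambda+\sum_{\alpha(x_0)\ge-1/2}\lambda^{1+\alpha(x)}-\sum_{\alpha(x_0)\ge1/2}\lambda^{\alpha(x)},\\
\operatorname{ch}\widetilde{\mathcal S}&=\operatorname{ch}\mathcal S+\sum_{\alpha>0}\big(\lambda^{\alpha(x)}-\lambda^{1+\alpha(x)}\big)=l\lambda+\operatorname{ch}M^0 .
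\end{align*}
The last equality follows from \eqref{wts}. In particular, all weights on $\widetilde{\mathcal S}$ lie in $(0,1]$. Give each coordinate on $V$ the weight in $(0,1]$ which corresponds to its $\tau$-eigenvalue.

We now have two coordinate systems on $\mathbf H$: the $b_{i,n}$, and the homogeneous coordinates on $\widetilde{\mathcal S}\times V$. In both, the weights lie in $(0,1]$ and $\tau$ acts in weight $\Delta$ by $e^{2\pi\sqrt{-1}\Delta}$. A coordinate of weight $\Delta$ in one system is therefore a series in the other whose terms have positive weights congruent to $\Delta$ modulo $\Z$. These weights are at least $\Delta$. So the two systems define the same filtration and have the same weights, which gives $\operatorname{ch}V=\operatorname{ch}M'$.

The coordinates on $\mathcal S\times V$ are homogeneous in the second system. They are algebraically independent there, because the Springer map is dominant. Hence their initial forms are algebraically independent. Their weights are the required ones, since the tangent space of $\mathcal S$ is dual to $\g^f$. Truncating them to polynomials in the $\theta_{i,a}$ of high enough degree does not change the initial forms. Lemma \ref{inR} completes the proof.
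\end{proof}

\section{The case $x=\rho^\vee/d$}

For $x=\rho^\vee/d$, the element $f_x$ is the sum of the $f_\alpha$ over the roots of height $d$. The following three values of $d$ are prime to $h$, and condition \eqref{adm} is immediate for them in every type. Here $\alpha_{\max}$ is the highest root.
\[
\begin{array}{c|c|l|c}
d&x_0&W^k(\g,f_x)&\frac12\dim M'\\ \hline
1&\rho^\vee&\text{principal $W$-algebra}&0\\
h-1&\alpha_{\max}^\vee/2&\text{minimal $W$-algebra}&h^\vee-l-1\\
h+1&0&V^k(\g)&0
\end{array}
\]
The first line is the conformal limit of \cite{FR}. For $\mathfrak{sl}_3$ the second line says that the deformed $W_3$-algebra near $t^2=-1$ is the Bershadsky--Polyakov algebra. For $E_8$ the third line says that eight deformed currents, each taken at $31$ points, recombine into the $248$ affine currents.

For $d=h+1$, Lemmas \ref{moment} and \ref{normal} also give a closed formula for the Wakimoto screening operators in all types. With the fields $\psi_{i,n}$, $1\le n\le h$, and the brackets \eqref{pb}, we have for generic $k$
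\[
V^k(\g)\simeq\bigcap_{i=1}^l\ker\oint V_i\cdot\operatorname{Res}_{w=0}\frac{dw}{w^{h+1}}\exp\sum_{n=1}^h\psi_{i,n}w^n .
\]
For $\mathfrak{sl}_2$ the residue is $\psi_2+\frac12\psi_1^2$, which is canonically conjugate to a multiple of $\psi_1$. This is the usual screening current of $\widehat{\mathfrak{sl}}_2$, as the example in Section 1 suggested.

\end{document}
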